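\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{lemme}[theo]{\sc Lemma}
\newtheorem{propo}[theo]{\sc Proposition}
\newtheorem{hyp}[theo]{\sc Assumption}
\newtheorem{nb}[theo]{\sc Remark}
\newtheorem{defi}[theo]{\sc Definition}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\d{\mathrm{d}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\U{\mathbf{U}}
\def\V{\mathbf{V}}
\def\B{\mathbf{B}}
\def\Q{\mathcal{Q}}
\def\K{\mathcal{K}}
\def\m{\mathfrak{m}}
\def\ep{\varepsilon}
\def\sub{\varepsilon^{-o(1)}}
\def\h{\mathsf{h}}
\def\s{\mathsf{s}}

\title[Honesty of inelastic hard-sphere dynamics]{Honesty of inelastic hard-sphere dynamics and long-time validity of the dissipative Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

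\begin{document}

\begin{abstract}
We derive the Boltzmann equation for granular gases from the deterministic dynamics of inelastic hard spheres on the three-dimensional torus, on any time interval on which it has a continuous solution with Gaussian tails. No smallness of the time or of the data is required. If the restitution coefficient exceeds an absolute constant $\alpha_0<1$, the particle dynamics is honest with probability tending to one: no inelastic collapse occurs. Tagged particles are then governed by the honest evolution family of a non-autonomous linear Boltzmann equation. For smaller restitution coefficients, the same limit holds after the removal of a vanishing fraction of the particles.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of T. Kato \cite{kato} on Kolmogorov's equations, solutions of linear kinetic equations have been built as series whose $n$-th term describes the particles having collided $n$ times. Honesty theory \cite{BA} asks whether the series accounts for all the mass, or whether some of it is lost in infinitely many collisions. Arlotti, Lods and Mokhtar-Kharroubi \cite{ALM} extended this theory to an evolution family $\U(t,s)$ perturbed by positive operators $\B(t)$. They showed that the perturbed family $\V=\sum_n\V_n$ is honest exactly when
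\begin{equation}\label{honest}
\lim_{n\to\infty}\int_s^t\|\B(r)\V_n(r,s)u\|\,\d r=0\qquad\forall u\geq0,\ t\geq s,
\end{equation}
and they applied this to Boltzmann equations with prescribed time-dependent cross-sections.

In a real gas, the cross-sections depend on time because the gas itself evolves, and the question behind \eqref{honest} is whether the series describes the collisions that particles actually undergo. Matthies and Stone \cite{MS} answered it for a tagged particle in a background whose particles do not interact. Our aim is to answer it for a fully interacting \emph{dissipative} gas. Honesty is then in doubt already at the microscopic level, since finitely many inelastic spheres can collide infinitely often in finite time. This is known as inelastic collapse \cite{MY,ZK,DV}.

Let us describe the setting. Spheres of diameter $\ep$ move freely on $\T^3=\R^3/\mathbb Z^3$. When two of them, with velocities $v,v_*$ and centres $x$, $x+\ep\omega$ ($\omega\in\mathbb S^2$), meet with $(v-v_*)\cdot\omega>0$, they leave with velocities
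\[
v-\tfrac{1+\alpha}{2}\big((v-v_*)\cdot\omega\big)\omega,\qquad v_*+\tfrac{1+\alpha}{2}\big((v-v_*)\cdot\omega\big)\omega ,
\]
where $\alpha\in(0,1)$ is the restitution coefficient. Conversely, an outgoing pair, $(v-v_*)\cdot\omega<0$, comes from
\begin{equation}\label{inverse}
\tilde v=v-\tfrac{1+\alpha}{2\alpha}\big((v-v_*)\cdot\omega\big)\omega,\qquad \tilde v_*=v_*+\tfrac{1+\alpha}{2\alpha}\big((v-v_*)\cdot\omega\big)\omega,
\end{equation}
and $|\tilde v|^2+|\tilde v_*|^2\geq|v|^2+|v_*|^2$. The dissipative Boltzmann equation is
\begin{equation}\label{boltz}
\partial_tf+v\cdot\nabla_xf+\Sigma f=\Q^+(f,f),\qquad f(0)=f_0,
\end{equation}
where, with $r_\pm=\max(\pm r,0)$,
\begin{align*}
\Q^+(u,w)(v)&=\alpha^{-2}\int_{\mathbb S^2\times\R^3}[(v-v_*)\cdot\omega]_-\,u(\tilde v)w(\tilde v_*)\,\d\omega\,\d v_*,\\
\Sigma(t,x,v)&=\int_{\mathbb S^2\times\R^3}[(v-v_*)\cdot\omega]_+\,f(t,x,v_*)\,\d\omega\,\d v_*.
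\end{align*}
With $f$ we associate, in $L^1(\T^3\times\R^3)$, the operators $\B(t)u=\Q^+(u,f(t))$ and
\[
\U(t,s)u(x,v)=\exp\Big(-\int_s^t\Sigma(r,x-(t-r)v,v)\d r\Big)u(x-(t-s)v,v).
\]
The following is in force throughout the paper.

\begin{hyp}\label{hypo}
Let $\alpha\in(0,1)$ and $T,A,\beta>0$ be arbitrary.
\begin{enumerate}[(i)]
\item $f$ is continuous on $[0,T]\times\T^3\times\R^3$, $0\leq f\leq Ae^{-\beta|v|^2}$, and $f$ is a mild solution of \eqref{boltz}, i.e. $f(t)=\U(t,0)f_0+\int_0^t\U(t,s)\B(s)f(s)\d s$.
\item $\varphi$ is continuous and $0\leq\varphi\leq f_0$.
\item The initial state of the spheres is the grand canonical one: a Poisson process of intensity $\mu f_0$, with $\mu=\ep^{-2}$, conditioned on the absence of overlaps. Each sphere is \emph{tagged}, independently of the others, with probability $\varphi/f_0$.
\end{enumerate}
\end{hyp}

We denote by $\V(t,s)$ the evolution family obtained by perturbing $\U$ by $\B$. It solves the non-autonomous linear Boltzmann equation $\partial_tu+v\cdot\nabla_xu+\Sigma u=\Q^+(u,f)$, it is honest, and $\V(t,0)f_0=f(t)$ (see Section \ref{sec:lim}).

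Since the particle dynamics need not exist for all times, we introduce a counter. Each sphere has \emph{depth} $0$ at time $0$, and two colliding spheres of depths $d,d_*$ both receive the depth $1+\max(d,d_*)$. Set
\[
\Lambda=\Big\lceil|\log\ep|\,\big(\log|\log\ep|\big)^{-1/2}\Big\rceil .
\]
In the \emph{censored dynamics}, two spheres whose collision would give them a depth larger than $\Lambda$ are removed. This dynamics is almost surely defined for all times, and it is the true one until the first removal. Our main result is the following.

\begin{theo}\label{main}
Let Assumption \ref{hypo} hold.
\begin{enumerate}[(1)]
\item For the censored dynamics, any $t\in[0,T]$ and any bounded measurable $\psi$,
\begin{equation}\label{lln}
\ep^2\sum_{i\text{ tagged}}\psi(x_i(t),v_i(t))\;\xrightarrow[\ep\to0]{}\;\int_{\T^3\times\R^3}\psi\;\V(t,0)\varphi\;\d x\,\d v\qquad\text{in probability}.
\end{equation}
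In particular, taking $\varphi=f_0$, the empirical measure of the gas converges to the solution $f(t)$ of \eqref{boltz}.
\item There is an absolute constant $\alpha_0<1$ such that, if $\alpha\in(\alpha_0,1)$, then with probability tending to one no sphere is removed during $[0,T]$. On this event the true dynamics exists on $[0,T]$ and each sphere collides at most $\Lambda$ times. Thus \eqref{lln} holds for the true dynamics.
\end{enumerate}
\end{theo}

We stress that $\alpha$ is fixed as $\ep\to0$, and that $\alpha_0$ depends neither on $T$ nor on $f$. Our value of $\alpha_0$ is certainly far from optimal. For $\alpha\leq\alpha_0$ we obtain only the censored statement, where the fraction of removed spheres tends to zero. Some convention at collapse seems unavoidable for small $\alpha$: three spheres can then collapse \cite{ZK}, and one expects about $\ep^{-1}$ three-body encounters per unit time.

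For elastic spheres, the Boltzmann equation was derived by Lanford \cite{lanford} for a fraction of the mean free time (see also \cite{GST}). Deng, Hani and Ma \cite{DHM,DHM2} reached the whole lifespan of a regular solution with Gaussian tails. For inelastic spheres, the BBGKY hierarchy is known at a formal level \cite{BDS}, and rigorous results exist on the collapse of a few particles \cite{DV} and on the inelastic Lorentz gas \cite{DN}. To our knowledge no derivation of \eqref{boltz} was available, even for short times; see \cite{villani} for a discussion of the problem. Besides collapse, the obstacle is that the flow contracts phase space. Each recollision multiplies the terms of Lanford's series by $\alpha^{-2}$, so that recollisions cannot be ignored even in upper bounds.

Several ideas are borrowed from the elastic theory. We work with the correlation errors of Pulvirenti and Simonella \cite{PS}. As in \cite{DHM}, we truncate the dynamics, cut time into short layers, and expand back to time $0$ only what differs from the Boltzmann solution. We limit the number of collisions in each layer as in \cite{BGS}, and we use cylinder estimates of the kind found in \cite{GST}. The treatment of recollisions is different from the cluster expansions and cutting algorithms of \cite{DHM}. Our whole expansion is one backward branching process issued from one or two particles. We do not count its recollisions, but the \emph{newly created flights which end in one}, and we prove that each of these costs a fixed power of $\ep$ (Proposition \ref{gain}). Since a particle collides at most $\Lambda=o(|\log\ep|)$ times, this absorbs all the factors $\alpha^{-2}$. The proof uses $\alpha<1$ through the invertibility of $v_*\mapsto\tilde v_*$, so it does not cover the elastic case.

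In Section \ref{sec:lim} we prove the honesty of $\V$ in a quantitative form. Section \ref{sec:hier} sets up the expansion, and Section \ref{sec:rec}, the core of the paper, estimates recollisions. The two parts of Theorem \ref{main} are proved in Sections \ref{sec:BG} and \ref{sec:hon}. Appendix \ref{app} extends to slightly inelastic spheres the uniform bound of Burago, Ferleger and Kononenko \cite{BFK} on the number of collisions.

Constants $C$ depend only on $\alpha,T,A,\beta$. We always take $\ep$ small. We write $\sub$ for a quantity which is $O(\ep^{-\delta})$ for every $\delta>0$, and $O(\ep^\infty)$ for one which is $O(\ep^k)$ for every $k$. The choice of $\Lambda$ ensures that, for all $C,c>0$,
\begin{equation}\label{Lambda}
C^\Lambda=\sub,\qquad\Lambda^{-c\Lambda}=O(\ep^\infty).
\end{equation}

\section{Honesty of the limiting evolution family}\label{sec:lim}

We begin with a bound on Dyson--Phillips iterates.

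\begin{lemme}\label{iter}
Let $u_k\geq0$ be functions on $[s,T]\times\T^3\times\R^3$ with $u_0\leq Ke^{-\beta|v|^2}$ and
\[
u_{k+1}(t)\leq\int_s^t\U(t,r)\big[\Q^+(u_k,f)+\Q^+(f,u_k)\big](r)\,\d r .
\]
Then $u_k\leq KC^kk^{-k/2}e^{-\beta|v|^2/2}$ for any $k\geq1$.
\end{lemme}

\begin{proof}
Fix $k$. If $0\leq u\leq e^{-\theta|v|^2}$ with $\theta\in[\beta/2,\beta]$, the energy inequality following \eqref{inverse} gives
\[
\Q^+(u,f)+\Q^+(f,u)\leq C(1+|v|)e^{-\theta|v|^2}\leq C\sqrt k\,e^{-(\theta-\beta/2k)|v|^2}.
\]
Apply this $k$ times. The time integrals contribute at most $T^k/k!$.
\end{proof}

For $u\geq0$ one has $\|\B(t)u\|=\|\Sigma(t)u\|$, whence $\int_s^t\|\B(r)\U(r,s)u\|\d r=\|u\|-\|\U(t,s)u\|$. This is the formally conservative case of \cite{ALM}, and $\V=\sum_n\V_n$ is the substochastic family given by $\V_0=\U$ and $\V_{n+1}(t,s)=\int_s^t\U(t,r)\B(r)\V_n(r,s)\d r$.

\begin{propo}\label{prop:hon}
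The family $\V$ satisfies \eqref{honest} and preserves mass. Moreover, if $0\leq u\leq f$ and $u(t)=\U(t,0)\varphi+\int_0^t\U(t,s)\B(s)u(s)\d s$, then $u(t)=\V(t,0)\varphi$.
\end{propo}

\begin{proof}
By induction, $\sum_{k\leq n}\|\V_k(t,s)u\|=\|u\|-\int_s^t\|\B(r)\V_n(r,s)u\|\d r$ for $u\geq0$. By Lemma \ref{iter} the integral tends to zero when $u\leq Ke^{-\beta|v|^2}$, hence for all $u\geq0$ by density. For the last claim, iterate the equation; the remainder tends to zero by Lemma \ref{iter}.
\end{proof}

We now split $f$ according to the \emph{mark} $(d,c)$ of a particle. Here $d$ is the depth, and $c=1$ or $0$ according as the particle is tagged or not. Set $g_{0,1}=\U(\cdot,0)\varphi$, $g_{0,0}=\U(\cdot,0)(f_0-\varphi)$ and, for $d\geq1$,
\[
g_{d,c}(t)=\int_0^t\U(t,s)\sum_{\max(d',d_*)=d-1}\ \sum_{c_*}\Q^+(g_{d',c},g_{d_*,c_*})(s)\,\d s .
\]

\begin{propo}\label{prop:g}
The functions $g_{d,c}$ are continuous, $\sum_dg_{d,1}(t)=\V(t,0)\varphi$, and
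\begin{equation}\label{tail}
0\leq f-\sum_{d<k}\sum_cg_{d,c}\leq C^kk^{-k/2}e^{-\beta|v|^2/2}\qquad\forall k\geq1.
\end{equation}
\end{propo}

\begin{proof}
Let $G_k=\sum_{d<k}\sum_cg_{d,c}$, so that $G_0=0$ and $G_{k+1}=\U f_0+\int\U\Q^+(G_k,G_k)$. By induction $G_k\leq f$, and continuity follows by dominated convergence. Lemma \ref{iter} applies to $u_k=f-G_k$ and gives \eqref{tail}. Hence $\sum_{d,c}g_{d,c}=f$, and $\sum_dg_{d,1}$ solves the equation of Proposition \ref{prop:hon}.
\end{proof}

\section{A hierarchy approach}\label{sec:hier}

\subsection{Construction of an auxiliary dynamics}

Two spheres $i,j$ form a \emph{slow pair} if
\[
|x_i-x_j|\leq\eta:=\ep^{9/10}\qquad\text{and}\qquad|v_i-v_j|\leq\vartheta:=\ep^{4/5}.
\]
Let $\chi_{ij}$ be the indicator of this condition. We add to the censored dynamics the rule that each slow pair is annihilated at rate $\kappa=\ep^{-1}$. This prevents particles from travelling together. We shall see that, with probability tending to one, no annihilation takes place. Note that
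\begin{equation}\label{slowrate}
\kappa\mu\,\eta^3\vartheta^3=\ep^{21/10}.
\end{equation}

The state of a particle is $z=(x,v,d,c)$ with $d\leq\Lambda$, and integrals in $z$ include sums over marks. We regard $g$ as a function of $(t,z)$. For a finite set $H$ of labels, let $F_H(t,(z_i)_{i\in H})$ be $\mu^{-|H|}$ times the intensity of the ordered $|H|$-tuples of distinct particles in the auxiliary dynamics, with $F_\emptyset=1$. It vanishes on overlapping configurations.

If $i,j$ are in outgoing contact at $Z$, let $\mathsf S_{ij}\Phi(Z)$ be $\alpha^{-2}$ times the sum of $\Phi$ over the incoming states which a collision maps to $Z$. These states have the velocities \eqref{inverse} and differ only by their depths. We set
\begin{multline*}
\mathcal C_i\Phi=\sum_{d_*,c_*}\int\Big([(v_i-v_*)\cdot\omega]_-\,\mathsf S_{i*}\Phi-[(v_i-v_*)\cdot\omega]_+\,\Phi\Big)\Big|_{x_*=x_i+\ep\omega}\d\omega\,\d v_*\\
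-\kappa\mu\int\chi_{i*}\,\Phi\,\d z_*
\end{multline*}
and $D=\partial_t+\sum_iv_i\cdot\nabla_{x_i}$.

\begin{lemme}\label{bbgky}
Along almost every free characteristic of the non-overlapping region, $F_H$ is absolutely continuous and
\[
DF_H=\sum_{i\in H}\mathcal C_iF_{H\cup\{*\}}-\kappa\sum_{\{i,j\}\subset H}\chi_{ij}F_H .
\]
At an outgoing contact of $i,j\in H$, one has $F_H=\mathsf S_{ij}F_H$.
\end{lemme}

\begin{proof}
The number of particles has all its moments, and each particle collides at most $\Lambda+1$ times. Between two removals the flow is piecewise a local diffeomorphism, and removals are projections. By induction on the number of events, grazing and multiple collisions have probability zero and the law of the state remains absolutely continuous. Likewise, the intensity of the tuples in which $i$ and $j$ are about to collide is a finite measure with a density with respect to the flux measure of the contact surface.

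Sum a test function over all tuples, follow the sum along a trajectory, and take expectations. The sum varies through transport, through events involving two members of the tuple, and through events involving one member and one other particle. Thus $DF_H$ is a finite measure. Its singular part is given by the fluxes on the contact surfaces, and this identifies the densities above with the traces of $F_H$. Its regular part is the stated one because $\mu\ep^2=1$. Finally, a collision multiplies both the velocity volume and the modulus of the normal relative velocity by $\alpha$, which gives the factor $\alpha^{-2}$.
\end{proof}

The operations performed below (transport, scattering, adding or dropping a particle) are nonsingular for these measures. We may therefore iterate Lemma \ref{bbgky}, and pointwise statements are meant along almost every characteristic.

\subsection{Equations for the correlation errors}

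Write $g_i=g(t,z_i)$ and $g^J=\prod_{i\in J}g_i$. The correlation errors are defined by either of the equivalent formulas
\begin{equation}\label{wick}
E_H=\sum_{J\subset H}(-1)^{|H\setminus J|}g^{H\setminus J}F_J,\qquad F_H=\sum_{J\subset H}g^{H\setminus J}E_J .
\end{equation}
For $i,j\in H$, set
\[
E_H^{ij}=g_iE_{H\setminus\{i\}}+g_jE_{H\setminus\{j\}}+g_ig_jE_{H\setminus\{i,j\}} .
\]
Then $E_H+E_H^{ij}$ is the part of the first sum in \eqref{wick} in which $J\supset\{i,j\}$. Consequently,
\begin{align}
E_H&=-E_H^{ij}&&\text{if $i,j$ overlap},\label{overlap}\\
E_H&=\mathsf S_{ij}(E_H+E_H^{ij})-E_H^{ij}&&\text{if $i,j$ are in outgoing contact}.\label{contact}
\end{align}
Let $\rho=\mathcal C_1(g\otimes g)-Dg$. Differentiating \eqref{wick}, we get in the non-overlapping region
\begin{multline}\label{eqE}
DE_H=\sum_{i\in H}\mathcal C_i\big(E_{H\cup\{*\}}+g_iE_{H\cup\{*\}\setminus\{i\}}+g_*E_H\big)+\sum_{i\in H}\rho_iE_{H\setminus\{i\}}\\
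-\kappa\sum_{\{i,j\}\subset H}\chi_{ij}(E_H+E_H^{ij}).
\end{multline}
The term in which both $i$ and $*$ carry a factor $g$ has cancelled, up to $\rho$. This is the only cancellation we use.

\begin{lemme}\label{small}
Let $b=\beta/4$. There is $\varrho=\varrho(\ep)\geq\ep$, tending to $0$, such that
\[
\sum_{d,c}g\leq Ae^{-b|v|^2},\qquad\sum_{d,c}|\rho|\leq\varrho\,e^{-b|v|^2},\qquad\sum_{d\geq\Lambda/2,\,c}(g+|\rho|)\leq O(\ep^\infty)e^{-b|v|^2}.
\]
Moreover, on non-overlapping configurations, $\sum_{\rm marks}|E_H(0)|\leq\prod_{i\in H}C\varrho\,e^{-b|v_i|^2}$.
\end{lemme}

\begin{proof}
The error $\rho$ has three sources: the shift $\ep\omega$ in $\mathcal C_1$, the absence of the depths $d>\Lambda$ from its loss term, and annihilation. By Proposition \ref{prop:g} and the bound on $f$,
\[
\lim_{y\to0}\ \sup_{t,x,v}\ e^{\beta|v|^2/2}\sum_{d,c}|g_{d,c}(t,x+y,v)-g_{d,c}(t,x,v)|=0 .
\]
This controls the first source, and the other two are controlled by \eqref{tail} and \eqref{slowrate}. The bound for $d\geq\Lambda/2$ follows from \eqref{tail} and \eqref{Lambda}, since each term of $\rho_{d,c}$ contains a factor $g$ of depth at least $d-1$.

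On non-overlapping configurations, $F_J(0)$ is $g^J$ times the probability that none of the balls $B(x_i,\ep)$, $i\in J$, contains the centre of a sphere of the gas. By inclusion--exclusion, $|E_H(0)|$ is $g^H$ times the probability that \emph{each} of the balls $B(x_i,\ep)$, $i\in H$, contains one. The $x_i$ are $\ep$-separated, so we can select $k\geq|H|/125$ disjoint balls. As $F_J(0)\leq g^J$, the probability is at most $(C\mu\ep^3)^k$. It suffices to take $\varrho\geq\ep^{1/125}$.
\end{proof}

\subsection{Expansion in backward histories}\label{sec:hist}

Fix $t\leq T$ and one or two particles at time $t$, the \emph{roots}. We expand $|E_H(t)|$ by moving backward in time. From now on, \emph{first}, \emph{before} and \emph{after} refer to the order of this backward construction.

Each pair of labels carries an independent Poisson clock of rate $\kappa$. The last term of \eqref{eqE} is accounted for by replacing $E_H$ with $-E_H^{ij}$ when the clock of a slow pair $\{i,j\}$ rings, and averaging over the clocks. To \emph{drop} a particle means to delete it and record a factor $g$ at its current state. To \emph{scatter} a pair means to apply \eqref{inverse} and record a factor $\alpha^{-2}$.

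In \emph{error mode}, Duhamel's formula for \eqref{overlap}--\eqref{eqE} gives the following rules. Particles move freely, except at two kinds of events.

\emph{Nodes}, numbered $a=1,2,\dots$, occur at times $t=t_0>t_1>t_2>\cdots$ over which we integrate. A present particle, the \emph{parent}, is chosen; let $(x_a,u_a)$ be its position and velocity.
\begin{itemize}
\item At a \emph{gain node} or a \emph{loss node}, a particle labelled $a$ is adjoined at $(x_a+\ep\omega_a,v_a)$, with weight $|(u_a-v_a)\cdot\omega_a|\,\d\omega_a\d v_a$. At a gain node the pair is outgoing and is scattered. At a loss node it is incoming and is left unchanged.
\item At a \emph{slow node}, a particle is adjoined at $(x_a+\eta y,u_a+\vartheta y')$, where $|y|,|y'|\leq1$, with weight at most $\ep^2\d y\,\d y'$.
\item At a \emph{sink}, the parent is dropped with the factor $|\rho|$ in place of $g$.
\end{itemize}
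At a gain, loss or slow node, one then keeps both particles or drops one of them.

\emph{Encounters} involve two present particles, and simultaneous ones are treated in a fixed order.
\begin{itemize}
\item At a \emph{contact}, one chooses one of the seven terms of \eqref{contact}: scatter and then drop none, one or both particles, or drop one or both without scattering.
\item At an \emph{overlap}, or at a \emph{ring} of the clock of a slow pair, one drops one or both particles.
\end{itemize}
A particle reaching time $0$ contributes the factor given by Lemma \ref{small}.

In \emph{positive mode} we bound $F_H$ by discarding the negative part of $\mathcal C_i$ in Lemma \ref{bbgky}. Only gain nodes and scattering contacts then occur, no particle is dropped, and an overlap or a ring gives the weight zero.

We alternate the two modes as follows. Let $L$ be an integer, to be fixed in Section \ref{sec:BG} independently of $\ep$, and let $\tau=T/L$. The $\ell$-th \emph{layer} is $[(\ell-1)\tau,\ell\tau]\cap[0,t]$. Let $m_\ell$ be the number of particles which enter it and $n_\ell$ the number of its nodes. We enter each layer in error mode. If the number of nodes in the layer reaches $m_\ell\lceil|\log\ep|\rceil$, we use $|E_H|\leq\sum_Jg^{H\setminus J}F_J$, i.e. we drop an arbitrary set of particles, and we continue in positive mode. At the bottom of the layer we then return to error mode through $F_H\leq\sum_Jg^{H\setminus J}|E_J|$.

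The resulting sequence of positions, velocities and choices is a \emph{history}. Marks play a passive role. Once they are given at the drops and at time $0$, they are determined everywhere by the collision rule, and a term is present only if no depth exceeds $\Lambda$. We keep only the histories for which this is possible. The \emph{weight} of a history is the product of its factors, summed over these marks. Thus $\sum_{\rm marks}|E_H(t)|$ is at most the total weight of all histories.

Each particle is scattered at most $\Lambda$ times. In positive mode, $\sum_i2^{d_i}$ does not increase along the construction, so $k$ particles produce at most $2^\Lambda k$ nodes. Setting
\[
p_\ell=m_\ell+n_\ell,\qquad n=\sum_\ell n_\ell,\qquad p=\sum_\ell p_\ell,
\]
we get $m_{\ell-1}\leq p_\ell\leq2^{\Lambda+1}(2+|\log\ep|)m_\ell$. Therefore the expansion is finite, and
\begin{equation}\label{nbar}
p\leq\bar n\qquad\text{for some integer }\bar n=\sub .
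\end{equation}

\begin{defi}
A \emph{flight} is a maximal piece of the trajectory of a particle which is not interrupted by a scattering or an encounter of that particle. It may have length zero. It is \emph{fresh} if it is born at a node, either as the flight of the \emph{adjoined} particle or, at a gain node, as that of the \emph{deflected} parent. The two flights born at a gain node are \emph{twins}. A fresh flight is \emph{hit} if it ends at an encounter. We denote by $\h$ the number of hit flights.
\end{defi}

Call a particle \emph{recolliding} if it takes part in an encounter. Unless it is a root, its first encounter ends a fresh flight. Hence there are at most $\h+2$ recolliding particles and at most $(\Lambda+1)(\h+2)$ encounters. The choices made at the successive encounters can be read from a \emph{word} of that length on seven letters.

Let $\s$ be the number of sinks plus the number of particles reaching time $0$, and let $\mathsf c$ be the number of contacts. Let $\K$ be the sum, over all particles, of $|v|^2$ at their drop or at time $0$. Since scattering does not decrease the energy, $\K$ bounds $\sum_i|v_i|^2$ at every stage, and also $\sum_{\rm roots}|v|^2+\sum_a|v_a|^2$. Here and below, sums and products involving $v_a$ or $u_a$ run over gain and loss nodes.

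The \emph{skeleton} of a history consists of the type, the parent and the drops of each node, the labels entering each layer, and the labels dropped at changes of mode. Given the \emph{profile} $(m_\ell,n_\ell)_\ell$, there are at most $\prod_\ell C^{p_\ell}p_\ell^{n_\ell}$ skeletons. Given the profile and the word, a history is determined by its skeleton, the clocks and the parameters of the nodes. On these data, let $\m$ be the product of the counting measure, the law of the clocks, the Lebesgue measure of the ordered times, and the measures
\[
(1+|v_a|)e^{-b|v_a|^2/2}\,\d\omega_a\d v_a\qquad\text{or}\qquad\ep^2\,\d y\,\d y'
\]
attached to the nodes. Each skeleton has mass at most $C^n\prod_\ell\tau^{n_\ell}/n_\ell!$. As $p_\ell^{n_\ell}/n_\ell!\leq e^{p_\ell}$, the total mass of $\m$ is at most $C_0^p\tau^n$, with $C_0$ independent of $L$ and $\ep$. By Lemma \ref{small}, the density of the weight with respect to $\m$ is at most
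\begin{equation}\label{weight}
\Theta\;C^p\,\alpha^{-2\mathsf c}\,\varrho^{\s}\,e^{-b\K/2}\prod_a(1+|u_a|),\qquad\Theta:=\prod_{\rm roots}e^{-b|v|^2/2}.
\end{equation}

\section{Estimate of recollisions}\label{sec:rec}

Set $\bar v=\bar n\lceil|\log\ep|\rceil=\sub$ and $\gamma=10^{-5}$. This section is devoted to the following result.

\begin{propo}\label{gain}
For $\ep$ small enough, and uniformly in $t$, the roots, the profile, the word and $j\geq0$,
\[
\m\big(\h=j,\ \K\leq\bar v^2\big)\leq C_0^p\,\tau^n\,\ep^{\gamma j}.
\]
\end{propo}

We may assume $1\leq j\leq2\bar n$. We fix the skeleton, and we show that the bound on its mass improves by the factor $\ep^{\gamma j}$. All speeds are at most $\bar v$, and there are at most $\sub$ flights. The probability that one of the clocks has a gap longer than $\ep^{1/2}$ in $[0,T]$ is at most $\exp(-\ep^{-1/3})$, which is negligible compared with $\ep^j$. So we also fix the clocks, with no such gap. We use the scales
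\[
\sigma=\ep^{19/20},\qquad\lambda=\ep^{1/400},\qquad q=\lceil j/200\rceil .
\]
It is enough to gain a factor $(\lambda\sub)^q$, because $\gamma<1/80000$.

We shall select $O(q)$ nodes and integrate their parameters separately. The order constraints on their times are then discarded. By \eqref{nbar}, this changes the factor $\prod_\ell\tau^{n_\ell}/n_\ell!$ by at most $(\sub)^q$. The number of ways of selecting and ordering these nodes is also at most $(\sub)^q$.

\subsection{Degenerate nodes}

The \emph{line} of a flight is the free trajectory which extends it. Two lines \emph{meet beyond time $s$} if their velocities differ by at most $\vartheta$, or if their distance is at most $\ep$ at some time of $[0,s-\sigma]$.

\begin{lemme}\label{tube}
Fix a time $s$, a point $y$ and $\sub$ lines of speed at most $\bar v$. Let $\mathcal W$ be the set of velocities $w$, $|w|\leq2\bar v$, of the lines which pass within $\ep$ of $y$ at time $s$ and meet one of the given lines beyond $s$. Each of the following sets has measure at most $\lambda^{19}\sub$:
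\begin{enumerate}[(a)]
\item the set $\mathcal W\subset\R^3$;
\item its orthogonal projection on any plane;
\item for any $u\in\R^3$, the set of $\omega\in\mathbb S^2$ such that $u+r\omega\in\mathcal W$ for some $r\geq\lambda$.
\end{enumerate}
\end{lemme}

\begin{proof}
Let one of the given lines have position $y_0$ at time $s$ and velocity $w_0$. If the distance is at most $\ep$ at time $s-s'$, where $\sigma\leq s'\leq T$, then $|y-y_0+k-s'(w-w_0)|\leq2\ep$ for one of $\sub$ vectors $k\in\mathbb Z^3$. So $w$ lies within $2\ep/\sigma=2\lambda^{20}$ of a straight line through $w_0$ which depends only on $k$. These cylinders also contain the ball $|w-w_0|\leq\vartheta$. This gives (a) and (b). For (c), take a plane containing $u$ and the axis of a cylinder. The component of $\omega$ normal to this plane is at most $2\lambda^{19}$.
\end{proof}

\begin{defi}
A node $a$ is \emph{degenerate} if one of the following holds:
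\begin{enumerate}[(D1)]
\item it is a slow node, or $t_{a-1}-t_a\leq\lambda$;
\item its parent is within $\eta$ of another particle present just before the node;
\item it is a gain node and $|(u_a-v_a)\cdot\omega_a|\leq\lambda$;
\item the line of a fresh flight born at $a$ meets, beyond $t_a$, the line of another particle present after the adjunction and the possible scattering.
\end{enumerate}
It is \emph{regular} if neither $a$ nor $a+1$ (when it exists) is degenerate.
\end{defi}

\begin{lemme}\label{degen}
The histories with at least $q$ degenerate nodes gain a factor $(\lambda\sub)^q$.
\end{lemme}

\begin{proof}
Given the parameters of the nodes $1,\dots,a-1$, we claim that those for which $a$ is degenerate have measure at most $\lambda\sub$. This is clear for (D1) and (D3).

For (D2), continue the history after $t_{a-1}$ without further nodes, and consider two flights. They come within $\eta$ of each other during at most $\sub$ time intervals. If their relative speed exceeds $\vartheta$, each interval has length at most $2\eta/\vartheta=2\ep^{1/10}$. Otherwise it has length at most $\ep^{1/2}$, because a ring would end the flights. This bounds the measure of the possible $t_a$.

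For (D4), fix $t_a$ and assume that (D3) fails. For fixed $\omega_a$, the velocity of the adjoined flight is an invertible affine function of $v_a$: at a gain node the determinant is $(\alpha-1)/2\alpha\neq0$. So Lemma \ref{tube}(a) applies to this flight. It also applies to the relative motion of two twins, whose relative velocity is again an invertible affine function of $v_a$. The deflected flight has velocity $u_a+r\omega_a$ with $r\geq\lambda$, and Lemma \ref{tube}(c) applies to it.

Now select $q$ degenerate nodes, fix the parameters of all the others, and integrate those of the selected nodes from the last to the first.
\end{proof}

Regular nodes have the following property.
\begin{itemize}
\item[(R)] Let $a$ be a regular gain or loss node. If the flight which one of its two particles follows just after $a$ ends at an encounter, then its line meets the line of its partner beyond $t_a$.
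\end{itemize}
For a ring, this holds because the velocities are $\vartheta$-close. Otherwise, note that no other node occurs in $[t_a-\sigma,t_a]$. During this time the two particles recede from each other, and all other particles stay at distance at least $\eta-\ep-2\bar v\sigma>\ep$ from them. So the encounter takes place in $[0,t_a-\sigma]$.

By (R) and (D4), if two \emph{fresh} flights end at the same encounter, then the node at which the younger one is born is not regular.

\subsection{Selection of tips and blocks}

Fresh flights form a forest: the \emph{children} of a flight $\phi$ are the fresh flights born at the nodes whose parent arrives along $\phi$. A fresh flight is \emph{active} if it, or one of its descendants, is hit. A \emph{spur} is an active deflected flight which has no active child and whose twin is active. Let $\mathcal F$ be the forest of the active flights which are not spurs. The twin of a spur is an adjoined flight, hence belongs to $\mathcal F$.

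A \emph{tip} is a leaf of $\mathcal F$. It has no active child, so it is hit. If it is a deflected flight, its twin is not active.

Split $\mathcal F$ into maximal paths in which each flight except the last has exactly one child in $\mathcal F$. A \emph{block} consists of three consecutive flights $\phi,\phi',\phi''$ of a path, where $\phi$ is not the first flight of the path, and where $\phi$ is hit or is the twin of a spur. None of these three flights has a twin in $\mathcal F$.

Tips and blocks are called \emph{units}. The \emph{nodes} of a unit are those at which its flights are born. Its \emph{hidden flights} are all the flights born at its first node, together with their descendants, with two exceptions:
\begin{itemize}
\item for a tip which is an adjoined flight, its twin and the descendants of this twin are not hidden;
\item for a block, $\phi''$ and its descendants are not hidden.
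\end{itemize}
In a tip, the only hidden flight which is hit is the tip itself. In a block, at least one hidden flight is hit, and the only possible ones are $\phi$, $\phi'$ and the spurs which are twins of $\phi,\phi',\phi''$. In particular each unit has at most five hidden hit flights. The first encounter of a hidden flight is the \emph{key encounter} of the unit.

\begin{lemme}\label{select}
A history with $\h=j$ and fewer than $q$ degenerate nodes contains $q$ tips, or $q$ disjoint blocks, all of whose nodes are regular and whose hidden flights have no encounter with a fresh flight.
\end{lemme}

\begin{proof}
Let $P$ be the number of tips, so that there are at most $2P$ paths. At least $j/2$ flights of $\mathcal F$ are hit or are twins of spurs. All of them start a block, except possibly the first and the last two of each path. Hence there are at least $(j/2-6P)/3$ disjoint blocks. Either $P$ or this number is at least $j/18$. In both families, distinct units have distinct nodes and disjoint sets of hidden flights.

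There are fewer than $j/200$ degenerate nodes, hence fewer than $j/100$ irregular ones. Each irregular node belongs to at most one unit. It also accounts for at most two encounters between fresh flights, which concern at most four units. At least $j/18-5j/100\geq j/200$ units remain.
\end{proof}

\subsection{Integration over the units}

We fix the nodes and flights of $q$ units as in Lemma \ref{select}, the hidden flight involved in each key encounter (the \emph{key flight}), and the order of the key encounters. In each unit we single out a variable, its \emph{handle}. The handle has the following two properties.
\begin{enumerate}[(H1)]
\item Varying it, with all other variables fixed, moves only the hidden flights of the unit, as long as these have had no encounter.
\item Lemma \ref{tube} bounds by $\lambda^{19}\sub$ the measure of the handles for which the key flight has its encounter with one of $\sub$ given lines.
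\end{enumerate}
In each case below, (H2) follows from (R). We write $v_a^\perp$ for the component of $v_a$ orthogonal to $\omega_a$, expressed in a measurable frame.

\emph{Tips.} For an adjoined tip born at $a$, the handle is $v_a^\perp$, with $\omega_a$ and $v_a\cdot\omega_a$ fixed. By \eqref{inverse}, it does not affect the parent, and it is the tangential velocity of the tip. We use Lemma \ref{tube}(b). For a deflected tip, the handle is $\omega_a$, and we use Lemma \ref{tube}(c).

\emph{Blocks.} Let $\phi,\phi',\phi''$ be born at $a,a',a''$, with velocities $w,w',w''$. We first take these velocities as variables.
\begin{itemize}
\item If $\phi$ is adjoined, we replace $(v_a,\omega_a)$ by $(w,\omega_a)$. The Jacobian is a nonzero constant.
\item If $\phi$ is deflected, then $w=u_a+r\omega_a$ with $r=\frac{1+\alpha}{2\alpha}|(u_a-v_a)\cdot\omega_a|\geq\lambda$. We replace $(v_a,\omega_a)$ by $(w,v_a^\perp)$, and polar coordinates give $\d v_a\d\omega_a\leq C\lambda^{-2}\d w\,\d v_a^\perp$.
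\end{itemize}
We do the same at $a'$ and $a''$. The flight $\phi''$ starts at $x_a+X$, where
\[
X=-(t_a-t_{a'})w-(t_{a'}-t_{a''})w'+\ep\sum\omega\ \in\R^3
\]
and the sum runs over those of the three nodes whose flight is adjoined. Both time differences exceed $\lambda$. We may thus replace either $w$ or $w'$ by $X$, at the cost of a factor $\lambda^{-3}$. Holding $X$ and $w''$ fixed freezes $\phi''$, which gives (H1). The choice of variables depends on the key flight:
\[
\begin{array}{l|c|c|c|c}
\text{key flight}&\text{replaced by }X&\text{handle}&\text{point }(s,y)&\text{Lemma \ref{tube}}\\\hline
\phi&w'&w&(t_a,x_a)&\text{(a)}\\
\text{twin of }\phi&w'&\omega_a&(t_a,x_a)&\text{(c), }u=u_a\\
\text{twin of }\phi'&w'&\omega_{a'}&(t_{a'},x_{a'})&\text{(c), }u=w\\
\phi'&w&w'&(t_{a''},x_a+X)&\text{(a)}\\
\text{twin of }\phi''&w&\omega_{a''}&(t_{a''},x_a+X)&\text{(c), }u=w'
\end{array}
\]
In each row, neither $y$ nor $u$ depends on the handle, and the key flight is within $\ep$ of $y$ at time $s$. When the key flight is a twin, it is a spur, so the flight of the block born at that node is adjoined and its $\omega$ is one of our variables. When the key flight is $\phi'$, the node $a''$ is a loss node lying on $\phi'$, and we apply (R) at $a''$.

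The change of variables in a unit depends on the other parameters only through $u_a$ at its first node, which is determined by the preceding nodes. If the units are ordered by their first nodes, the global change of variables is therefore triangular. It costs at most $C\lambda^{-9}$ per unit. Each new variable ranges over a set of measure at most $\sub$.

\begin{proof}[Proof of Proposition \ref{gain}]
By Lemmas \ref{degen} and \ref{select}, it remains to treat the histories with $q$ units as above. Let $\xi_1,\dots,\xi_q$ be the handles, in the order of the key encounters. Fix all the other variables, as well as $\xi_1,\dots,\xi_{k-1}$.

We define a \emph{reference history} by running the construction while ignoring the particles which are on a hidden flight of one of the units $k,\dots,q$. In a block, the flight $\phi''$ is started at time $t_{a''}$ from $(x_a+X,w'')$. Which particles are ignored is read from the skeleton, since they are given no encounter. We stop if the construction ceases to make sense, if the word is exhausted, or if a speed exceeds $\bar v$. By (H1), the reference history does not depend on $\xi_k,\dots,\xi_q$. It contains at most $\sub$ flights.

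Now let $\xi_k,\dots,\xi_q$ be any values producing one of the histories under consideration. Before its $k$-th key encounter, no hidden flight of the units $k,\dots,q$ has an encounter. By induction on the successive events, its other particles follow the reference history until then, and use the same letters of the word. The partner in the $k$-th key encounter is not fresh, hence not hidden. So it lies on a line of the reference history, and so does the parent at the first node of unit $k$. By (H2), $\xi_k$ belongs to a set of measure at most $\lambda^{19}\sub$ which does not depend on $\xi_{k+1},\dots,\xi_q$.

Fubini's theorem gives the factor $(\lambda^{19}\lambda^{-9}\sub)^q$, which is more than enough.
\end{proof}

\section{Application to the Boltzmann--Grad limit}\label{sec:BG}

We now choose $L$ and sum the expansion.

\begin{lemme}\label{sum}
There are $L$ and $K$, independent of $\ep$, with the following property. Let $\mathcal H$ be a set of histories with a given profile, word and value of $\s$, with $\h=j$, with at most $\mathsf c$ contacts, and with $R-1\leq\K<R$. If $\m(\mathcal H)\leq\delta\,(2C_0)^p\tau^n$, then the total weight of $\mathcal H$ is at most
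\begin{equation}\label{sumbound}
\Theta\;\delta^{1/2}\,\alpha^{-2\mathsf c}\;2^{-p-n}\,K^{j+2}\,(K\varrho)^{\s}\,e^{-bR/4}.
\end{equation}
\end{lemme}

\begin{proof}
At a node of layer $\ell$, the sum of $(1+|u_a|)^2$ over the possible parents is at most $2(p_\ell+R)$. Summing over the parents from the last node to the first, we get
\[
\int_{\mathcal H}\prod_a(1+|u_a|)^2\,\d\m\leq C^p\tau^n\prod_\ell\Big(1+\frac R{p_\ell}\Big)^{n_\ell}\leq C^p\tau^n\Big(1+\frac{2L}b\Big)^ne^{bR/2},
\]
where we used $1+R/p_\ell\leq(1+2L/b)(1+bR/(2Lp_\ell))$. By \eqref{weight} and the Cauchy--Schwarz inequality, the weight of $\mathcal H$ is at most
\[
\Theta\,\delta^{1/2}\alpha^{-2\mathsf c}\varrho^{\s}e^{-bR/4}\;C_1^p\,\big(T/\sqrt L\big)^n,
\]
with $C_1\geq1$ independent of $L$ and $\ep$.

It remains to bound $p$. Follow the history from the top of layer $\ell$ to the top of the first layer $\ell'\leq\ell$ in which the positive mode is used, or to time $0$ if there is none. Meanwhile, the number of particles decreases only at encounters and at sinks. Moreover $m_{\ell'}\leq n/|\log\ep|$. Hence $m_\ell\leq j+2+\s+n/|\log\ep|$ and, for small $\ep$,
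\[
p\leq2n+L(j+2+\s).
\]
Write $C_1^p=2^{-p}(2C_1)^p$, choose $L$ so that $(2C_1)^2T/\sqrt L\leq1/2$, and set $K=(2C_1)^L$.
\end{proof}

The sum of $2^{-p}$ over all profiles is at most $4^L$, and $K\varrho\leq1/2$ for small $\ep$. For $\h=j$, the number of words times $\alpha^{-2\mathsf c}$ is at most
\[
(7\alpha^{-2})^{(\Lambda+1)(j+2)}=(\sub)^{j+2}.
\]
If $R\leq\bar v^2$, Proposition \ref{gain} allows $\delta=\ep^{\gamma j}$. If $R>\bar v^2$, we take $\delta=1$ and use $e^{-bR/8}\leq\ep^{2\bar n}\leq\ep^j$. Summing \eqref{sumbound} over all the parameters, we obtain
\begin{equation}\label{tailh}
\text{total weight of }\{\h\geq j\}\ \leq\ \Theta\,\ep^{\gamma j/3}\,\sub\qquad\forall j\geq0 .
\end{equation}

\begin{propo}\label{errors}
Uniformly in $t\leq T$, one has $\sum_{\rm marks}|E_H(t)|\leq\Theta\,\sub$ for $|H|\in\{1,2\}$. Moreover, $\|E_H(t)\|_{L^1}\to0$ as $\ep\to0$.
\end{propo}

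\begin{proof}
The first claim is \eqref{tailh} with $j=0$. If there are two roots, we may exclude the configurations where their velocities are $\vartheta$-close or their lines come within $\ep$ of each other during $[0,t]$. Indeed, the integral of $\Theta$ over this set is $O(\ep^2)$.

The histories with $\h\geq1$ have total weight $o(1)\Theta$ by \eqref{tailh}. A history with $\h=0$ has no encounter at all, because the first one would involve the initial flights of two roots. For such a history we use the empty word and $\mathsf c=0$. The number of particles then decreases only at sinks, unless the positive mode is used. So either $\s\geq1$ or $n\geq|\log\ep|$. By \eqref{sumbound}, these histories have total weight $O(\varrho+2^{-|\log\ep|})\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
By \eqref{wick} and Proposition \ref{errors}, $\sum_{\rm marks}F_{\{1,2\}}\leq\Theta\,\sub$. By \eqref{slowrate}, the expected number of annihilations is at most
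\[
\kappa\mu^2\int_0^T\!\!\int\chi_{12}F_{\{1,2\}}\leq\ep^{1/10}\,\sub\longrightarrow0 .
\]
Thus the auxiliary and censored dynamics coincide on $[0,T]$ with probability tending to one, and it suffices to consider the former.

Let $Y$ be the left-hand side of \eqref{lln}, and let $\bar\psi(z)=c\,\psi(x,v)$. Then
\[
\mathbb E\,Y=\int\bar\psi\,F_{\{1\}},\qquad\mathbb E\,Y^2=\int\bar\psi\otimes\bar\psi\;F_{\{1,2\}}+\mu^{-1}\int\bar\psi^2F_{\{1\}} .
\]
By Propositions \ref{errors} and \ref{prop:g}, the mean of $Y$ tends to $\int\psi\,\V(t,0)\varphi$ and its variance tends to zero.
\end{proof}

\section{Application to the honesty of the particle dynamics}\label{sec:hon}

Let $N=10^6$. By Proposition \ref{bfk} of the Appendix, there are $\alpha_0<1$ and $B$ such that, for $\alpha>\alpha_0$, a system of at most $N$ spheres in $\R^3$ has at most $B$ collisions. We assume from now on that $\alpha>\alpha_0$.

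\begin{propo}\label{deep}
The sum of $F_{\{1,2\}}(t)$ over the marks with $\max(d_1,d_2)=\Lambda$ is at most $\Theta\,\ep^3\sub$.
\end{propo}

\begin{proof}
We expand $F_{\{1,2\}}$ by \eqref{wick}. The terms in which a root of depth $\Lambda$ carries a factor $g$ are $O(\ep^\infty)\Theta$, by Lemma \ref{small} and Proposition \ref{errors}. It remains to bound the weight of the histories, with one or two roots, in which a root has depth $\Lambda$. We first discard three families.
\begin{itemize}
\item Those with $\h\geq9\cdot10^5$ have weight at most $\Theta\,\ep^3\sub$, by \eqref{tailh}.
\item Those with $\K>|\log\ep|^{3/2}$ have weight $O(\ep^\infty)\Theta$, by the factor $e^{-bR/4}$ in \eqref{sumbound}.
\item The terms in which some particle is dropped with depth at least $\Lambda/2$ also have weight $O(\ep^\infty)\Theta$. Indeed, by Lemma \ref{small}, one of the at most $\bar n$ factors $Ae^{-b|v|^2}$ or $\varrho e^{-b|v|^2}$ can be replaced by $O(\ep^\infty)e^{-b|v|^2}$.
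\end{itemize}
In the remaining histories there are at most $N$ recolliding particles. Follow the root of depth $\Lambda$, and at each scattering continue with the particle of larger depth. This gives a \emph{chain} with at least $\Lambda/2$ scatterings.

Call \emph{lineage} an increasing sequence of nodes in which the parent of each node is the parent or the adjoined particle of the preceding one. Let $k$ be the length of the longest lineage. We claim that $k\geq c\Lambda$ for some $c>0$.

The nodes having a given particle as parent form a lineage. So at most $N(k+1)$ nodes involve a recolliding particle. Cut $[0,t]$ at these nodes, at the drops of recolliding particles, and into intervals of length at most $|\log\ep|^{-3/4}/(10N)$. On each piece, the recolliding particles follow the exact inelastic dynamics. Each group of them which is connected by collisions stays in a set of diameter less than $1/2$, so it can be lifted to $\R^3$. By the choice of $\alpha_0$,
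\[
\mathsf c\leq C\big(1+k+|\log\ep|^{3/4}\big).
\]
Next, attach a lineage to each particle. For a root, take the nodes of which it is the parent. For a particle adjoined at $a$, take the lineage of its parent up to $a$, followed by the nodes of which it is itself the parent. The contacts split the chain into stretches, and the nodes of a stretch belong to the lineage of the particle followed at its end. This particle is recolliding, except possibly for the last stretch. Therefore $\Lambda/2\leq\mathsf c+(N+1)k$, and the claim follows.

Hence some layer $\ell$ contains a lineage of $k'=\lceil c\Lambda/L\rceil$ nodes. These nodes can be chosen in at most $2^{n_\ell}$ ways. For each of them except the first, there are then $2$ possible parents instead of $p_\ell\geq k'$. Counting skeletons, we can apply Lemma \ref{sum} with $\delta=L(2/k')^{k'-1}$, which is $O(\ep^\infty)$ by \eqref{Lambda}. As $\h$ is bounded, the sum of \eqref{sumbound} over the other parameters is $O(\ep^\infty)\Theta$.
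\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
In the auxiliary dynamics, the expected number of collisions at which a pair is removed is
\[
\frac{\mu^2\ep^2}{2}\int_0^T\!\!\int[(v_1-v_2)\cdot\omega]_+\sum_{\max(d_1,d_2)=\Lambda}\ \sum_{c_1,c_2}F_{\{1,2\}}\Big|_{x_2=x_1+\ep\omega}\d\omega\,\d x_1\d v_1\d v_2\,\d t .
\]
By Proposition \ref{deep}, this is at most $\ep\cdot\sub$. The expected number of annihilations also tends to zero. So, with probability tending to one, the auxiliary, censored and true dynamics coincide on $[0,T]$. Finally, the number of collisions of a sphere never exceeds its depth.
\end{proof}

\begin{nb}
The restriction on $\alpha$ was used only to bound $\mathsf c$. Thus part (2) of Theorem \ref{main} holds for every $\alpha\in(0,1)$ for which the number of collisions of at most $10^6$ spheres in $\R^3$ is uniformly bounded.
\end{nb}

\appendix

\section{Technical bound on the number of collisions}\label{app}

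For $\alpha=1$, the next result is due to Burago, Ferleger and Kononenko \cite{BFK}. Their proof unfolds the billiard trajectory into a geodesic, which is not possible when $\alpha<1$. We argue directly, in the spirit of Sinai's proof for polyhedral angles \cite{sinai} and of the virial arguments of Vaserstein \cite{vas} and Illner \cite{illner}.

\begin{propo}\label{bfk}
For every $N$ there are $\alpha_N<1$ and $B_N<\infty$ such that, if $\alpha\in(\alpha_N,1)$, any trajectory of at most $N$ spheres in $\R^3$, made of finitely many successive binary collisions, has at most $B_N$ collisions.
\end{propo}

We scale the diameter to $1$ and assume $\alpha\geq1/2$. Let $X,V\in\R^{3N}$ be the positions and velocities, and write $x_{ij}=x_i-x_j$, $v_{ij}=v_i-v_j$. In this Appendix time runs forward, and constants depend only on $N$. A collision of $i$ and $j$ adds $\pi x_{ij}$ to $v_i$ and $-\pi x_{ij}$ to $v_j$, where
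\[
\pi=\tfrac{1+\alpha}2|x_{ij}\cdot v_{ij}^-|=\tfrac{1+\alpha}{2\alpha}|x_{ij}\cdot v_{ij}^+| .
\]
It decreases $|V|^2$ by $\delta\pi^2$, where $\delta=2(1-\alpha)/(1+\alpha)$.

\begin{lemme}\label{local}
There are $c_0,C>0$ such that, for $\alpha$ close enough to $1$, an interval $\mathcal I$ with $|\mathcal I|\sup_{\mathcal I}|V|\leq c_0$ contains at most $C$ collisions.
\end{lemme}

\begin{proof}
We argue by induction on the number of distinct pairs which collide in $\mathcal I$. We may assume that these pairs connect all the spheres. For a subinterval $J$, let $P_J$ be the sum of the impulses $\pi$ in $J$, and let $\Delta_JV$ be the increment of $V$. Set $P=P_{\mathcal I}$.

Take $c_0\leq1/4$, fix $t_0\in\mathcal I$, and put the origin at $x_1(t_0)$. Then $|X(t_0)|\leq2N^{3/2}$, and each collision increases $X(t_0)\cdot V$ by $\pi\,x_{ij}(t_0)\cdot x_{ij}(t)\geq\pi/2$. Hence
\begin{equation}\label{nondeg}
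|\Delta_JV|^2\geq cP_J^2,\qquad c=(16N^3)^{-1},
\end{equation}
and in particular $|\mathcal I|P\leq Cc_0$.

Let $I\subset\mathcal I$ be a \emph{round}, i.e. an interval in which each of these pairs collides. Let $V_0$ be the velocity at one end of $I$, and let $w$ be the corresponding value of $v_{ij}$. When $i,j$ collide in $I$, one has $|x_{ij}\cdot w|\leq4P_I$. At all times,
\[
\tfrac{\d}{\d t}\,x_{ij}\cdot w=v_{ij}\cdot w\geq-\tfrac14|v_{ij}-w|^2\geq-P^2 .
\]
With $\zeta=4P_I+|\mathcal I|P^2$, we get $x_{ij}\cdot w\geq-\zeta$ after $I$ and $x_{ij}\cdot w\leq\zeta$ before $I$.

Let $J$ be the part of $\mathcal I$ after $I$, and take $V_0$ at the right end of $I$. Then, by \eqref{nondeg},
\[
0\geq|V_0+\Delta_JV|^2-|V_0|^2\geq-2\zeta P_J+cP_J^2 .
\]
If instead $J$ is the part before $I$ and $V_0$ is taken at the left end, then
\[
\delta P_J^2\geq|V_0-\Delta_JV|^2-|V_0|^2\geq-2\zeta P_J+cP_J^2 .
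\]
For $\delta\leq c/2$, it follows that $P\leq P_I+6\zeta/c\leq CP_I+Cc_0P$. If $c_0$ is small, we obtain $P\leq CP_I$. So there are at most $C$ disjoint rounds. Split $\mathcal I$ into successive minimal rounds and a remainder. The remainder, and each round without its last collision, involve fewer pairs, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bfk}]
We argue by induction on $N$, the case $N=1$ being trivial. Consider a piece of trajectory with exactly $M$ collisions. We show that $M$ is at most a constant $B_N$, provided that $(1-\alpha)M$ is small enough. Applying this with $M=B_N+1$ defines $\alpha_N$ and proves the result.

We work in the frame of the centre of mass. A collision dissipates at most the fraction $1-\alpha^2$ of $|V|^2$, so after rescaling time we may assume $1/2\leq|V|\leq1$. Split the collisions into successive minimal \emph{groups} which connect all the spheres, and a remainder. By induction, each of these has at most $NB_{N-1}+1$ collisions. It suffices to bound the number of groups.

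Choose the origin of time where $|X|$ is minimal on the piece, and let $R\geq1/2$ be this minimum. The vector $Y=X-tV$ is constant between collisions. At a collision at time $t$, the quantity $|Y|^2$ jumps by $-2t\pi-\delta t^2\pi^2$. Hence $|Y|\leq R$ for $t\geq0$. For $t<0$ we use $tv_{ij}=x_{ij}-y_{ij}$, which gives $|t|\pi\leq C(1+|Y^+|)$, and therefore
\[
1+|Y^-|^2\leq(1+C\delta)(1+|Y^+|^2).
\]
As $\delta M$ is small, $|Y|\leq CR$ on the whole piece. In particular, $|v_{ij}^\pm|\leq CR/|t|$ at each collision.

If all the collisions of a group occur at times $|t|\geq t_1$, then all velocities differ by at most $CR/t_1$ during this group. Since their mean is zero and $|V|\geq1/2$, we get $t_1\leq CR$. Thus all the groups, except at most two, lie in $[-CR,CR]$.

During a group of duration $s$, mutual distances are at most $N(1+2s)$, so $R\leq N^{3/2}(1+2s)$. If $R\geq2N^{3/2}$, each group lasts at least $R/(4N^{3/2})$, and their number is bounded. Otherwise $[-CR,CR]$ has bounded length, and Lemma \ref{local} bounds the number of collisions it contains.
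\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} L. Arlotti, B. Lods, M. Mokhtar-Kharroubi, Non-autonomous honesty theory in abstract state spaces with applications to linear kinetic equations, arXiv:1303.7100.

\bibitem{BA} J. Banasiak, L. Arlotti, \emph{Perturbations of positive semigroups with applications}, Springer, 2006.

\bibitem{BGS} T. Bodineau, I. Gallagher, L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} \textbf{203} (2016).

\bibitem{BDS} J. J. Brey, J. W. Dufty, A. Santos, Dissipative dynamics for hard spheres, \emph{J. Stat. Phys.} \textbf{87} (1997).

\bibitem{BFK} D. Burago, S. Ferleger, A. Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, \emph{Ann. of Math.} \textbf{147} (1998).

\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

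\bibitem{DHM2} Y. Deng, Z. Hani, X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

\bibitem{DN} T. Dolmaire, A. Nota, Boltzmann--Grad limit for the inelastic Lorentz gas, Part I, preprint, 2025.

\bibitem{DV} T. Dolmaire, J. J. L. Vel\'azquez, Collapse of inelastic hard spheres in dimension $d\geq2$, \emph{J. Nonlinear Sci.} \textbf{34} (2024).

\bibitem{GST} I. Gallagher, L. Saint-Raymond, B. Texier, \emph{From Newton to Boltzmann: hard spheres and short-range potentials}, European Mathematical Society, 2013.

\bibitem{illner} R. Illner, On the number of collisions in a hard sphere particle system in all space, \emph{Transport Theory Statist. Phys.} \textbf{18} (1989).

\bibitem{kato} T. Kato, On the semi-groups generated by Kolmogoroff's differential equations, \emph{J. Math. Soc. Japan} \textbf{6} (1954).

\bibitem{lanford} O. E. Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Phys.} \textbf{38}, Springer, 1975.

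\bibitem{MS} K. Matthies, G. Stone, Derivation of a non-autonomous linear Boltzmann equation from a heterogeneous Rayleigh gas, \emph{Discrete Contin. Dyn. Syst.} \textbf{38} (2018).

\bibitem{MY} S. McNamara, W. R. Young, Inelastic collapse and clumping in a one-dimensional granular medium, \emph{Phys. Fluids A} \textbf{4} (1992).

\bibitem{PS} M. Pulvirenti, S. Simonella, The Boltzmann--Grad limit of a hard sphere system: analysis of the correlation error, \emph{Invent. Math.} \textbf{207} (2017).

\bibitem{sinai} Ya. G. Sinai, Billiard trajectories in a polyhedral angle, \emph{Russian Math. Surveys} \textbf{33} (1978).

\bibitem{vas} L. N. Vaserstein, On systems of particles with finite-range and/or repulsive interactions, \emph{Comm. Math. Phys.} \textbf{69} (1979).

\bibitem{villani} C. Villani, Mathematics of granular materials, \emph{J. Stat. Phys.} \textbf{124} (2006).

\bibitem{ZK} T. Zhou, L. P. Kadanoff, Inelastic collapse of three particles, \emph{Phys. Rev. E} \textbf{54} (1996).

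\end{thebibliography}

\end{document}
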